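\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\ctr}{\mathsf{ctr}}
\newcommand{\e}{\epsilon}

\title{Constant-Distortion Tree Embeddings for\\ Constrained Median Problems and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the \emph{constrained median} problem: choose a set of facilities from an arbitrary family of allowed sets, minimizing its opening cost plus the demand-weighted distance from the clients to the set. Constant-factor algorithms have been found one constraint at a time, while the general-purpose tool, embedding into a tree, loses a logarithmic factor. We show that this loss can be avoided. From the metric and the demands alone, we sample an ultrametric instance on the same facilities in which \emph{every} set of facilities costs at least as much as before and, in expectation, at most $9.3$ times as much. Hence a class of constraints has a constant-factor approximation in general metrics if and only if it has one in ultrametrics.

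A variant of the embedding gives $(1+2e+\e)$-approximations for: (a) a linear matroid together with any fixed number of polynomially bounded budgets, none of which is violated; and (b) facilities that are sold in pairs. We also show that constraints can raise the approximation threshold above the value $1+2/e<1.736$ for $k$-median. It is NP-hard to achieve the factor $1.755$ with a partition matroid and one budget, or to achieve it for matroid median by a Lagrangian-multiplier-preserving algorithm.
\end{abstract}

\section{Introduction}
This paper asks which side constraints on the open facilities a facility location algorithm can afford. In the \emph{constrained median problem}, a set $\F$ of facilities and a set $\D$ of clients lie in a finite metric space with rational distances $c$. Distinct points may be co-located. Client $j$ has demand $d_j>0$, and the \emph{connection cost} of a nonempty set $S\subseteq\F$ is
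\[
C(S)=\sum_{j\in\D}d_j\,c(j,S),\qquad\text{where } c(j,S)=\min_{i\in S}c_{ij}.
\]
The input also describes a family $\Sc$ of nonempty \emph{allowed} sets and a nonnegative opening cost $f(S)$. We want to minimize $f(S)+C(S)$ over $S\in\Sc$.

With additive opening costs, the best-studied choices of $\Sc$ give $k$-median, matroid median and knapsack median. Each has needed its own constant-factor algorithm. For $k$-median the first is in~\cite{CGTS}, and the threshold is now known to be $1+2/e$~\cite{OAI}. For matroid median, the factor $16$ of~\cite{KKNSS} was reduced to $8$ by Swamy~\cite{Swamy} and to $7.081$ in~\cite{KLS}. For knapsack median, see~\cite{Kumar,Swamy,KLS,GMZ}. Swamy also proved that two arbitrary matroids make the problem inapproximable. He traced the difference to the number of laminar systems that define the vertices of the polytopes in his rounding. This explains the reach of one method, but leaves open which constraints are approximable. To our knowledge, the only method that applies to every constraint is to embed the metric into a random ultrametric, which loses a factor $O(\log n)$ on $n$ points~\cite{Bartal,FRT}.

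We prove three things.
\begin{itemize}
\item There is a tree embedding with \emph{constant} distortion for the connection cost (Section~\ref{embed}). It outputs a random ultrametric instance on $\F$ whose connection cost $U$ satisfies
\[
C(S)\le U(S)\quad\text{and}\quad \E[U(S)]\le 9.3\,C(S)\qquad\text{for every nonempty }S\subseteq\F .
\]
The embedding never looks at $\Sc$ or $f$, and it solves no linear program. It follows that, up to the factor $9.3$, \emph{every constrained median problem is as easy in general metrics as in ultrametrics} (Corollary~\ref{dichotomy}). The construction extends to penalties, squared distances and all other monotone connection costs (Section~\ref{extn}).

\item If a network may replace the tree, the distortion drops to $1+2e+\e$, where $1+2e<6.44$ (Section~\ref{improved}). Textbook algorithms then give what we believe are the first constant factors for several constraints (Section~\ref{apps}). One of them combines a linear matroid with polynomially bounded knapsack constraints, without violating any of them.

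\item The best achievable constant depends on the constraint (Section~\ref{hard}). A partition matroid with one budget is a case covered by our algorithms, and it is NP-hard within $1.755$, which is strictly above the threshold for $k$-median. The same reduction shows that the Lagrangian-multiplier-preserving factor $1+2/e+\e$, available for facility location~\cite{OAI,HMM}, does not extend to matroid median unless $\mathrm P=\mathrm{NP}$.
\end{itemize}
We do not claim that our constants are optimal, and we do not determine the threshold for matroid median itself.

The embedding differs from the classical ones in that it \emph{moves the demand}. This cannot be avoided: if the clients stay in place and distances may not shrink, then the distortion is $\Omega(\log n)$ even on a line (Appendix~\ref{inplace}). Moving demand to well-separated centers is also the first step of the LP-rounding algorithms in~\cite{CGTS,KKNSS,Swamy}. There the centers are chosen by their cost in a fractional solution, so the step is tailored to that solution. Our main observation is that a random choice works for all solutions at once. We use the pivot rule of Ailon, Charikar and Newman~\cite{ACN}, with pivots sampled in proportion to demand. The resulting movement of demand is reversible, so it leaves the expected demand at every client unchanged.

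The closest work in technique is Etesami's $(1+2e)$-approximation for data placement~\cite{Etesami}, a special case of matroid median. He writes the fractional cost as an integral over radii, selects disjoint balls at each scale by their LP mass, and routes flow through overlapping balls. The network in Section~\ref{improved}, and the constant $1+2e$, are his. What we add is a selection of balls that needs no fractional solution, together with the passage to ultrametrics. These are what free the method from the constraint. Randomly shifted geometric scales were used for median problems in~\cite{KLS}.

The closest work in aim is that of Chakrabarty and Negahbani~\cite{CN}, who characterize the down-closed constraints under which the robust \emph{center} problem is approximable. Tree embeddings for clustering appear in~\cite{CCGG,MN}, with super-constant loss. The constant \emph{average} distortion of~\cite{ABN} concerns distances between pairs of points, not distances to an arbitrary set.

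\section{Laminar cost functions}\label{laminar}
We use $i$ for facilities and $j,k$ for clients, and write $[P]$ for the indicator of a statement $P$. An \emph{ultrametric} is a metric in which $c_{xz}\le\max(c_{xy},c_{yz})$ for all points $x,y,z$. A family of sets is \emph{laminar} if any two members are disjoint or nested. A \emph{laminar cost function} on $\F$ has the form
\[
U(S)=\pi_0+\sum_{L\in\Lc}\pi_L\,[L\cap S=\emptyset],
\]
where $\Lc$ is a laminar family of nonempty subsets of $\F$ and the \emph{penalties} $\pi_0,\pi_L$ are nonnegative rationals. The next lemma lets us work with these functions in place of ultrametrics.

\begin{lemma}\label{realize}
Given a laminar cost function $U$, we can construct in polynomial time a set of clients with demands, and an ultrametric on $\F$ and these clients, such that every nonempty $S\subseteq\F$ has connection cost exactly $U(S)$.
\end{lemma}

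\begin{proof}
Discard the sets of penalty zero, and add $\F$ as the root of $\Lc$. The penalty of the root is never paid. For $L\ne\F$, let $p(L)$ be the parent of $L$ and let $a_L=\sum_{K\in\Lc,\,K\subseteq L}\pi_K>0$. Define heights by
\[
h(\F)=1,\qquad h(L)=h(p(L))\,(1-\pi_L/a_L).
\]
Heights decrease down the tree. They are zero exactly at the \emph{leaves}, by which we mean the minimal sets other than the root. Let the distance between two distinct facilities be the height of the smallest member of $\Lc$ containing both. This is an ultrametric.

In each leaf $L$, place a client of demand $\pi_L/h(p(L))$ at one of the facilities of $L$. The total demand inside any $L\ne\F$ is then $a_L/h(p(L))$. This is immediate for a leaf. For any other $L$, the children contribute $(a_L-\pi_L)/h(L)=a_L/h(p(L))$ by induction.

The distance from a client to $S$ is the height of the smallest member that contains the client and meets $S$. This equals the sum of $h(p(L))-h(L)$ over the members $L$ that contain the client and miss $S$. So each $L$ that misses $S$ contributes $(h(p(L))-h(L))\,a_L/h(p(L))=\pi_L$ to the connection cost. Finally, if $\pi_0>0$, add a client of demand $\pi_0$ at distance $1$ from all other points.
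\end{proof}

\section{A simple embedding with distortion 9.3 via random pivots}\label{embed}
We first construct a random laminar cost function with distortion $9.3$. Section~\ref{improved} reuses the analysis to obtain distortion $1+2e+\e$ with a richer class of functions. We assume that some distance is positive, since otherwise $C\equiv0$. Let $B(j,\rho)=\{i\in\F:c_{ij}\le\rho\}$.

\subsection{Overview of the algorithm}
The connection cost is an integral over radii:
\[
C(S)=\int_0^\infty\sum_j d_j\,[B(j,\rho)\cap S=\emptyset]\,d\rho .
\]
If the balls formed a laminar family, this would already be a laminar cost function. Two kinds of overlap are in the way.

First, balls of the same radius overlap. We keep a disjoint subfamily and move each client to a nearby center whose ball was kept. A facility near a center is near all of its clients, so after scaling we do not underestimate $C(S)$. The danger is that we overestimate it, by moving much demand to a center that happens to be far from $S$. Since $S$ is unknown, we ask for a random clustering in which every client receives, on average, exactly its own demand. Step~I provides one.

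Second, balls of different radii overlap. We use geometrically increasing scales, and enlarge each ball to swallow the smaller sets that it touches. The enlargements form a convergent geometric series, so they cost only a constant factor.

\subsection{Clustering at a single scale}
\paragraph{Step I: Moving demands to random centers.}
The input is a graph on the clients, which we call the \emph{conflict graph}. Start with $R=\D$. While $R\neq\emptyset$, pick $k\in R$ with probability $d_k/d(R)$, where $d(R)=\sum_{j\in R}d_j$, and declare $k$ a \emph{center}. Set $\ctr(j)=k$ for $j=k$ and for every neighbor $j\in R$ of $k$, and remove these clients from $R$. No two centers are adjacent. Let $d'_k=\sum_{j:\ctr(j)=k}d_j$, which is zero if $k$ is not a center.

\begin{lemma}\label{pivot}
For every conflict graph and every client $k$, we have $\E[d'_k]=d_k$.
\end{lemma}

\begin{proof}
Condition on the set $R$ at the start of an iteration. If $j,k\in R$ are equal or adjacent, then the expected demand moved from $j$ to $k$ in this iteration is $d_jd_k/d(R)$. Otherwise it is zero. In both cases it is symmetric in $j$ and $k$. Summing over the iterations gives
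\[
d_j\Pr[\ctr(j)=k]=d_k\Pr[\ctr(k)=j].
\]
Now sum over $j$. The left side becomes $\E[d'_k]$ and the right side becomes $d_k$.
\end{proof}

\subsection{Combining the scales}\label{combine}
\paragraph{Step II: Choosing the scales.}
Fix a rational $q>1$ and an integer $m\ge1$, and put
\[
\tau=q^m,\qquad \eta=\frac{q(\tau-1)}{m(q-1)} .
\]
Let $\delta$ be the smallest positive distance. Pick $\theta$ uniformly from $\{0,\dots,m-1\}$ and set $r_t=(\delta/\tau)\,q^{\theta+mt}$ for $t=0,\dots,T$, where $T$ is the first index for which $r_T$ is at least the diameter of the space. Then $r_0<\delta$, and $T$ is polynomial in the input size. \emph{Level} $t$ consists of the radii in $I_t$, where $I_0=[0,r_0]$ and $I_t=(r_{t-1},r_t]$ for $t\geq1$. Let $t(x)$ denote the level of $x$. For every $x$ between $\delta$ and the diameter,
\begin{equation}\label{shift}
\E[r_{t(x)}]\le\eta x .
\end{equation}
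Indeed, let $s\ge m$ be the least integer with $(\delta/\tau)q^s\ge x$. Then $r_{t(x)}=(\delta/\tau)q^{s+u}<xq^{u+1}$, where $u=(\theta-s)\bmod m$ is uniform on $\{0,\dots,m-1\}$.

\paragraph{Step III: Building the laminar family.}
We maintain a partition of $\F$, starting with the partition $\Pc_{-1}$ into singletons. For $t=0,\dots,T$, do the following.
\begin{enumerate}
\item For a client $j$ and $\rho\in I_t$, let $\bar B(j,\rho)$ be the union of the parts of $\Pc_{t-1}$ that meet $B(j,\rho)$.
\item Let $j$ and $k$ conflict if $\bar B(j,r_t)\cap\bar B(k,r_t)\ne\emptyset$. Run Step~I on all clients, with their original demands and fresh randomness. Call the resulting centers $D_t$, the assignment $\ctr_t$, and the moved demands $d^t_k$.
\item Let $\Pc_t$ consist of the nonempty sets $\bar B(k,r_t)$ with $k\in D_t$, and the parts of $\Pc_{t-1}$ that lie in none of them.
\end{enumerate}
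Set $\Delta_0=0$ and $\Delta_t=2r_t+2\Delta_{t-1}$ for $t\geq 1$. If $\tau>2$, then induction gives $\Delta_t\le\frac{2\tau}{\tau-2}\,r_t$.

\begin{lemma}\label{geom}
(i) The sets $\bar B(k,\rho)$, over all $t$, $k\in D_t$ and $\rho\in I_t$, form a laminar family.
(ii) If $\ctr_t(j)=k$, $\rho\in I_t$ and $i\in\bar B(k,\rho)$, then $c_{ij}\le\rho+\Delta_t$. If $t=0$, then $c_{ij}=0$.
\end{lemma}

\begin{proof}
Within a level, the sets of one center are nested and the sets of different centers are disjoint. A set of level $t$ is a union of parts of $\Pc_{t-1}$, whereas a set of a lower level lies inside one such part. This proves (i).

At level $0$, a ball contains only facilities co-located with its client, and conflicting clients are co-located. So (ii) holds for $t=0$, and the parts of $\Pc_0$ have diameter $0$.

Let $t\ge1$, and assume that the parts of $\Pc_{t-1}$ have diameter at most $\Delta_{t-1}$. Every $i\in\bar B(k,\rho)$ then has $c_{ik}\le\rho+\Delta_{t-1}$. Hence the parts of $\Pc_t$ have diameter at most $2r_t+2\Delta_{t-1}=\Delta_t$, which maintains the assumption. If $\ctr_t(j)=k\ne j$, then some part of $\Pc_{t-1}$ meets both $B(j,r_t)$ and $B(k,r_t)$, so $c_{jk}\le2r_t+\Delta_{t-1}$. Adding the bounds on $c_{ik}$ and $c_{jk}$ proves (ii).
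\end{proof}

\paragraph{Step IV: Setting the penalties.}
Let $\mu$ be Lebesgue measure on $[0,r_T]$, plus an atom of mass $\Delta_{t+1}-\Delta_t$ at $r_t$ for each $t<T$. It is chosen so that
\begin{equation}\label{mu}
\mu\bigl([0,x)\bigr)=x+\Delta_{t(x)}\qquad\text{for all }x\in[0,r_T].
\end{equation}
A \emph{probe} of level $t$ is a pair $(k,\rho)$ with $k\in D_t$ and $\rho\in I_t$. The \emph{weight} of a set $X$ of probes is
\[
\omega(X)=\sum_{t=0}^T\sum_{k\in D_t}d^t_k\cdot\mu\bigl(\{\rho\in I_t:(k,\rho)\in X\}\bigr).
\]
(All sets of radii that we measure are finite unions of intervals.) The output is
\[
U(S)=\omega\bigl(\{(k,\rho):\bar B(k,\rho)\cap S=\emptyset\}\bigr).
\]
As $\rho$ ranges over $I_t$, the set $\bar B(k,\rho)$ takes at most $|\F|+1$ values. So $U$ is a laminar cost function that we can write down in polynomial time. The probes with $\bar B(k,\rho)=\emptyset$ supply its constant term.

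Lemma~\ref{lower} will show that $U$ dominates $C$, and Lemma~\ref{upper} will bound its expectation. Both hold for any nondecreasing sequence $0=\Delta_0,\dots,\Delta_T$ determined by $\theta$, and for any conflict graphs that depend only on $\theta$ and on earlier levels. We use this generality in Section~\ref{improved}.

\begin{lemma}\label{lower}
Let $S\ne\emptyset$ and let $X$ be a set of probes. Suppose that $c(j,S)\le\rho+\Delta_t$ whenever $(k,\rho)\notin X$ is a probe of level $t$ and $\ctr_t(j)=k$. Then $\omega(X)\ge C(S)$.
\end{lemma}

\begin{proof}
Expanding $d^t_k$ gives $\omega(X)=\sum_jd_j\,\mu(J_j)$, where $J_j=\{\rho:(\ctr_{t(\rho)}(j),\rho)\in X\}$. Fix $j$ and let $x=c(j,S)$. By the hypothesis and~\eqref{mu}, the set $J_j$ contains the initial interval $J=\{\rho\in[0,r_T]:\mu([0,\rho))<x\}$. If $J=[0,r_T]$, then $\mu(J)\ge r_T\ge x$. Otherwise $J=\bigcap_{\rho\notin J}[0,\rho)$, so $\mu(J)=\inf_{\rho\notin J}\mu([0,\rho))\ge x$.
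\end{proof}

\begin{lemma}\label{upper}
Suppose that $\Delta_t\le\kappa r_t$ for all $t$. For $S\neq\emptyset$, let $X_S$ be the set of probes $(k,\rho)$ with $B(k,\rho)\cap S=\emptyset$. Then $\E[\omega(X_S)]\le(1+\kappa\eta)\,C(S)$.
\end{lemma}

\begin{proof}
Fix $\theta$. Whatever happens at the earlier levels, Lemma~\ref{pivot} gives $\E[d^t_k]=d_k$ for every client $k$. Also, $B(k,\rho)$ misses $S$ exactly when $\rho<c(k,S)$. Therefore
\[
\E[\omega(X_S)\mid\theta]=\sum_{k\in\D}d_k\,\mu\bigl([0,c(k,S))\bigr).
\]
Let $x=c(k,S)$. If $x=0$, then the term of $k$ vanishes. Otherwise $x\ge\delta$, and by~\eqref{mu} the term is at most $d_k(x+\kappa r_{t(x)})$. Now average over $\theta$ using~\eqref{shift}.
\end{proof}

\begin{theorem}\label{main}
Given $\F$, $\D$, the demands and the metric, we can sample in polynomial time an ultrametric instance on $\F$ whose connection cost $U$ has the following properties. For every nonempty $S\subseteq\F$, we always have $U(S)\ge C(S)$, and $\E[U(S)]\le9.3\,C(S)$.
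\end{theorem}

\begin{proof}
Take $q=1.001$ and $m=1600$. Then $4.949<\tau<4.95$, so $\eta<2.472$ and $\kappa=2\tau/(\tau-2)<3.357$. Lemmas~\ref{geom}(ii) and~\ref{lower} give $U(S)\ge C(S)$. Since $\bar B(k,\rho)\supseteq B(k,\rho)$, we have $U(S)\le\omega(X_S)$. So Lemma~\ref{upper} applies, and $1+\kappa\eta<9.3$. Lemma~\ref{realize} turns $U$ into an ultrametric instance.
\end{proof}

A \emph{constraint class} is any collection of triples $(\F,\Sc,f)$, in any encoding. An instance of the class consists of such a triple together with arbitrary clients, demands and distances.

\begin{corollary}\label{dichotomy}
If a constraint class has an $\alpha$-approximation algorithm on ultrametrics, then it has a randomized $9.3\alpha$-approximation algorithm on all metrics. In particular, a class has a randomized constant-factor approximation on all metrics if and only if it has one on ultrametrics.
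\end{corollary}

\begin{proof}
Run the given algorithm on the sampled instance, with the same $\Sc$ and $f$. If $S$ is its output and $O$ is an optimal solution to the original instance, then
\[
\E[f(S)+C(S)]\le\E[f(S)+U(S)]\le\alpha\,\E[f(O)+U(O)]\le\alpha\bigl(f(O)+9.3\,C(O)\bigr).\qedhere
\]
\end{proof}

\subsection{Improvement to distortion $1+2e+\e$}\label{improved}
Part of the loss above comes from enlarging the balls. We can avoid the enlargement by letting a small ball pass its facility on to any one of the larger balls that it touches, as in Etesami's network~\cite{Etesami}.

A \emph{network cost function} is given by an acyclic digraph on a node set $V\supseteq\F$, with no arcs entering $\F$, and by penalties $\pi_v\ge0$ that vanish on $\F$. An \emph{$S$-routing} is a collection of node-disjoint directed paths, one starting at each $i\in S$. A path may be a single node. The value $U(S)$ is the minimum, over all $S$-routings, of the total penalty of the nodes that lie on no path.

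We choose the scales as in Step~II. We now set $\Delta_{-1}=\Delta_0=0$ and $\Delta_t=2r_t+\Delta_{t-1}$ for $t\ge1$, so that $\Delta_t\le\frac{2\tau}{\tau-1}r_t$. The measure $\mu$, the probes and their weights are defined as in Step~IV.

\begin{enumerate}
\item[A1.] \textbf{Clustering.} At each level $t$, run Step~I with $j$ and $k$ in conflict if $B(j,r_t)\cap B(k,r_t)\ne\emptyset$.
\item[A2.] \textbf{Building the network.} Group together the probes $(k,\rho)$ that have the same level, the same center and the same ball $B(k,\rho)$. Each group becomes a node, whose penalty is the weight of the group. Order these nodes by level, and within a level by the size of the ball. Add an arc from each facility to every node whose ball contains it. Add an arc from each node to every later node whose ball meets its own.
\end{enumerate}

\paragraph{Analysis.}
At level $t$, the quantity $\Delta_t-\Delta_{t-1}$ bounds both the diameter of a ball and the distance from a client to its center. (At level $0$ all of these are zero.) An arc within a level joins nested balls of the same center.

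\begin{lemma}\label{netgeom}
(i) If a path starting at facility $i$ visits the node of a level-$t$ probe $(k,\rho)$, then $c_{ij}\le\rho+\Delta_t$ for every $j$ with $\ctr_t(j)=k$.
(ii) Some $S$-routing visits every node whose ball meets $S$.
\end{lemma}

\begin{proof}
For (i), we show by induction on $t$ that every level-$t$ ball on the path contains a point within distance $\Delta_{t-1}$ of $i$. The level-$t$ balls on the path increase, so it suffices to treat the first one. If its predecessor is $i$, then it contains $i$. Otherwise it meets a preceding ball of some level $s<t$. By induction and the diameter bound, all of that ball is within distance $\Delta_{s-1}+(\Delta_s-\Delta_{s-1})\le\Delta_{t-1}$ of $i$. This completes the induction. Hence $c_{ik}\le\Delta_{t-1}+\rho$, and we add $c_{jk}\le\Delta_t-\Delta_{t-1}$.

For (ii), give each node whose ball meets $S$ to one facility of $S$ in that ball. The balls given to $i$ all contain $i$. So, taken in order, they form a path starting at $i$.
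\end{proof}

\begin{theorem}\label{network}
For every fixed $\e>0$, we can sample in polynomial time a network cost function $U$ such that, for every nonempty $S\subseteq\F$, we always have $U(S)\ge C(S)$, and $\E[U(S)]\le(1+2e+\e)\,C(S)$.
\end{theorem}

\begin{proof}
Given an $S$-routing, let $X$ consist of the probes whose nodes it does not visit. Lemmas~\ref{netgeom}(i) and~\ref{lower} give $\omega(X)\ge C(S)$, so $U(S)\ge C(S)$. Lemma~\ref{netgeom}(ii) gives $U(S)\le\omega(X_S)$. Take $q=1+1/m$, so that $\eta=q(\tau-1)$, and take $\kappa=2\tau/(\tau-1)$. The factor in Lemma~\ref{upper} is then $1+2(1+1/m)^{m+1}$, which tends to $1+2e$ as $m$ grows.
\end{proof}

\begin{remark}\label{lmp}
An algorithm is a \emph{Lagrangian-multiplier-preserving} (LMP) $\alpha$-approximation if its output $S$ satisfies $\alpha f(S)+C(S)\le\alpha\bigl(f(O)+C(O)\bigr)$ for an optimal solution $O$. Our embeddings do not touch the opening costs. So if $\alpha$ is the distortion, minimizing $\alpha f+U$ over $\Sc$ gives the LMP guarantee in expectation.
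\end{remark}

\section{Extension to penalties and general connection costs}\label{extn}
Suppose that client $j$ pays $\phi_j(c(j,S))$, where $\phi_j$ is nondecreasing, $\phi_j(0)=0$, and $\phi_j$ can be evaluated in polynomial time. Let $\Phi(S)=\sum_j\phi_j(c(j,S))$. Since Step~I is run afresh at every level, each level can use its own demands.

\begin{theorem}\label{general}
We can sample in polynomial time a laminar cost function $U$ such that, for every nonempty $S$, we always have $U(S)\ge\Phi(S)$, and $\E[U(S)]\le\sum_j\phi_j\bigl(20\,c(j,S)\bigr)$. If every $\phi_j$ is concave, we can instead ensure $\E[U(S)]\le10.8\,\Phi(S)$.
\end{theorem}

\begin{proof}
Use the scales and the numbers $\Delta_t$ of Section~\ref{combine}. Let $G_0=0$ and $G_t=r_t+\Delta_t$ for $t\ge1$. Run Step~III for the levels $t<T$, giving client $j$ the demand $w_{jt}=\phi_j(G_{t+1})-\phi_j(G_t)$ at level $t$. Clients with $w_{jt}=0$ are left out of that level. Put
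\[
U(S)=\sum_{t<T}\sum_{k\in D_t}d^t_k\,[\bar B(k,r_t)\cap S=\emptyset].
\]
Fix $j$, and let $t$ be the first index with $c(j,S)\le G_t$. At each level $s<t$ in which $j$ takes part, Lemma~\ref{geom}(ii) shows that the set of its center misses $S$. So $j$ contributes at least $\sum_{s<t}w_{js}=\phi_j(G_t)\ge\phi_j(c(j,S))$ to $U(S)$.

For the upper bound, write $x_j=c(j,S)$. Lemma~\ref{pivot} and the inclusion $\bar B\supseteq B$ give
\[
\E[U(S)\mid\theta]\le\sum_j\ \sum_{t:\,r_t<x_j}w_{jt}=\sum_j\phi_j\bigl(G_{t(x_j)}\bigr).
\]
Clients with $x_j=0$ contribute nothing. For the others, $G_{t(x_j)}\le(1+\kappa)r_{t(x_j)}$, where $\kappa=2\tau/(\tau-2)$. With $q=4$ and $m=1$, this is at most $20x_j$. With the parameters of Theorem~\ref{main}, its expectation is at most $(1+\kappa)\eta x_j\le10.8\,x_j$. For concave $\phi_j$, Jensen's inequality and $\phi_j(10.8x)\le10.8\,\phi_j(x)$ finish the proof.
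\end{proof}

Thus Corollary~\ref{dichotomy} holds for squared distances, with $400$ in place of $9.3$. It also holds, with $10.8$, when client $j$ may pay a penalty $d_jp_j$ instead of connecting. For this we take $\phi_j(x)=d_j\min(x,p_j)$, and we check the empty solution separately if it is allowed.

\section{Applications}\label{apps}
In this section the opening costs are additive. For each constraint below, we minimize $f+U$ over $\Sc$, either exactly or within $1+\e$, where $U$ comes from Theorem~\ref{main} or~\ref{network}. By Markov's inequality, a sample has $U(O)\le(1+\e)\E[U(O)]$ with probability at least $\e/(1+\e)$. So we may repeat and keep the best solution, and the factors below hold with high probability. A dash means that we know of no earlier constant factor.

\begin{center}
\begin{tabular}{|p{2.7in}|p{0.85in}|p{2.1in}|}\hline
\textbf{Constraint} & \textbf{Our factor} & \textbf{Earlier published factor}\\\hline
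Matroid & $1+2e+\e$ & $7.081$~\cite{KLS}; $1+2e$ for data placement~\cite{Etesami}\\\hline
Linear matroid and $O(1)$ polynomially bounded budgets & $1+2e+\e$ & ---\\\hline
At most $k$ pairs of facilities & $1+2e+\e$ & constant in a bipartite case~\cite{CCS}\\\hline
Knapsack and a finite-state condition & $9.3+\e$ & ---\\\hline
\end{tabular}
\end{center}

We encode routings as follows. Let $E$ consist of the arcs of the network, a loop at every node, and an \emph{opening element} $i$ for every facility $i$. An arc $(u,v)$ leaves $u$ and enters $v$, and costs $0$. The loop at $v$ both leaves and enters $v$, and costs $\pi_v$. The opening element $i$ enters node $i$, leaves no node, and costs $f_i$. Call $Z\subseteq E$ \emph{admissible} if every node is entered by exactly one element of $Z$ and left by at most one.

Admissible sets with opening elements $S$ correspond to $S$-routings, with loops at exactly the unvisited nodes. Indeed, a node whose loop is in $Z$ is left by no arc of $Z$. So tracing back from any other node, we reach an opening element. Hence $f(S)+U(S)$ is the least cost of an admissible set with opening elements $S$. To exclude $S=\emptyset$, we guess one open facility and delete its loop.

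\paragraph{Matroid median.}
The allowed sets are the nonempty independent sets of a matroid $M$ on $\F$.

\medskip\noindent\emph{Reduction to matroid intersection.}
Let $N_1$ be the partition matroid on $E$ that permits one element entering each node. Let $N_2$ be the direct sum of $M$, on the opening elements, and the partition matroid that permits one element leaving each node. We need a cheapest common independent set of size $|V|$. This is weighted matroid intersection, which is solvable in polynomial time~\cite{Schrijver}.

\paragraph{A linear matroid with budgets.}
Now $M$ is represented by a rational matrix, and there are integer weight functions $w^1,\dots,w^s$ on $\F$, where $s$ is fixed and the weights are polynomially bounded in absolute value. An allowed set must be independent and must satisfy given upper and lower bounds on every $w^\ell(S)$. Some restriction on the weights is needed, since two knapsack constraints with binary weights already make the zero-cost question NP-hard; see~\cite{CLLW}. An algorithm for several knapsack constraints, without a matroid and with violated budgets, appears in~\cite{HPST}.

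\medskip\noindent\emph{Reduction to exact matroid intersection.}
We use the following result of Camerini, Galbiati and Maffioli~\cite{CGM}. Given two matroids represented by rational matrices, and integer weights on their common ground set, a common base of prescribed weight can be found with high probability, if one exists, in time polynomial in the input size and the largest weight.

Both $N_1$ and $N_2$ have rational representations. Multiply the matrix of $N_2$ on the left by a random integer matrix with $|V|$ rows. Dependent sets stay dependent, and a fixed optimal admissible set $Z$ stays independent with high probability. So $Z$ becomes a common base, and every common base is admissible and respects $M$.

Guess the largest cost $\Gamma$ of an element of $Z$, and delete the costlier elements. If $\Gamma>0$, round the remaining costs up to multiples of $\e\Gamma/|V|$. This raises the cost of $Z$ by at most $\e\Gamma$, and hence by a factor of at most $1+\e$. Give weight zero to the elements outside $\F$. All common bases have the same size, so we may shift the weights to be nonnegative. Now encode the rounded cost and $w^1,\dots,w^s$ as the digits of one polynomially bounded weight. Try every target that satisfies the budgets, and keep the cheapest solution found.

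\paragraph{Facilities sold in pairs.}
The facilities are partitioned into pairs, each pair has a price, and we may buy at most $k$ pairs. Overlapping pairs are handled by making co-located copies. When every pair has one facility in each of two far-apart spaces, this is $k$-median under the sum of two metrics, studied in~\cite{CCS}. With triples in place of pairs, deciding whether the cost can be zero includes exact cover by $3$-sets, so no factor is achievable unless $\mathrm P=\mathrm{NP}$.

\medskip\noindent\emph{Reduction to perfect matching.}
Make two vertices $v^{\rm in},v^{\rm out}$ for every node $v$. An arc or loop from $u$ to $v$ becomes an edge $u^{\rm out}v^{\rm in}$ of the same cost. A pair $\{i,i'\}$ becomes an edge $i^{\rm in}i'^{\,\rm in}$ that costs the price of the pair. Add $2k$ dummy vertices, joined at no cost to each other and to all out-vertices. A matching that covers the in-vertices using $s$ pair edges and no dummies leaves exactly $2s$ out-vertices uncovered. So it extends to a perfect matching if and only if $s\le k$. Hence a cheapest perfect matching, which can be found in polynomial time~\cite{Schrijver}, gives a cheapest admissible set that buys at most $k$ pairs.

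\paragraph{A knapsack with a finite-state condition.}
Each facility has a weight, given in binary, and a label from a commutative monoid, given by its table. An allowed set has weight at most a budget, and its labels must combine to an element of a given target set. Congruence conditions and a fixed number of further polynomially bounded budgets are examples.

\medskip\noindent\emph{Reduction to dynamic programming.}
Use the laminar function behind Theorem~\ref{main}, and add $\F$ and all singletons to its family with penalty zero where they are missing. Round the opening costs and penalties as above, now to multiples of $\e\Gamma/(|\F|+|\Lc|)$. For each member $L$ of the family, tabulate the least weight of a subset of $L$ for each combined label, each rounded cost incurred within $L$, and each answer to whether the subset is empty. The table of $L$ is obtained by merging the tables of its children one at a time, and then charging $\pi_L$ to the empty subset.

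\section{Hardness beyond $1+2/e$}\label{hard}
We finally show that a constraint can be approximable and still be strictly harder than a cardinality bound.

\begin{theorem}\label{hardthm}
Unless $\mathrm P=\mathrm{NP}$, neither of the following exists in polynomial time.
\begin{enumerate}
\item[(i)] A $1.755$-approximation when the allowed sets are the independent sets of a partition matroid that contain at most a given number of facilities from one given subset. This holds even without opening costs.
\item[(ii)] An LMP $1.755$-approximation for matroid median with a partition matroid.
\end{enumerate}
\end{theorem}

We start from Feige's coverage gap~\cite{Feige}, in the form given in~\cite{FLT}. For all $\gamma,\e'>0$, given a family $\Ac$ of subsets of a set $\Omega$ and an integer $p$, it is NP-hard to distinguish the case that $p$ sets cover $\Omega$ from the case that, for every $\ell\le\gamma p$, any $\ell$ sets leave at least a $(1-1/p)^\ell-\e'$ fraction of $\Omega$ uncovered. Take $\e=10^{-5}$, $\e'=\e/2$ and $\gamma=\ln(1/\e)$. We may assume that $p\ge2/\e$, since smaller $p$ can be handled by enumeration. Because $(1-1/p)^\ell\ge e^{-\ell/p}-1/p$, the second case implies:
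\begin{equation}\label{no}
\text{for every $\ell\ge0$, any $\ell$ sets leave at least an $e^{-\ell/p}-\e$ fraction of $\Omega$ uncovered.}
\end{equation}

We take the product of this instance with itself, an idea used by Krishnaswamy and Sviridenko~\cite{KS} for two-level facility location. We give it the distances $1$ and $3$ of Guha and Khuller~\cite{GK}, and use the matroid to tie it to the stars from the standard integrality-gap example for $k$-median.

\paragraph{The instance.}
The space has two parts, at distance $3$ from each other.
\begin{itemize}
\item The first part has a \emph{grid client} $(u,v)$ of demand $6/(7|\Omega|^2)$ for all $u,v\in\Omega$. It has a facility $x_{AB}$, called a \emph{server}, for all $A,B\in\Ac$. The distance from $x_{AB}$ to $(u,v)$ is $1$ if $u\in A$ and $v\in B$, and $3$ otherwise. Two servers, or two grid clients, are at distance $2$.
\item The second part has facilities $h_A$, called \emph{hubs}, and $s_{AB}$, called \emph{spokes}, for all $A,B\in\Ac$. The distance from $h_A$ to $s_{AB}$ is $1$, and all other distances between these facilities are $2$. A client of demand $1/(7p^2)$ is co-located with each spoke.
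\end{itemize}
This is a metric: all positive distances lie in $\{1,2,3\}$, and no two points at distance $3$ are both at distance $1$ from a third. The partition matroid permits at most $p$ hubs, and at most one facility from each set $\{x_{AB},s_{AB}\}$. Let $\sigma(S)$ be the number of servers in $S$, divided by $p^2$.

Opening a server closes its spoke, which is cheap only if the corresponding hub is open. But the servers that share one of the few open hubs overlap in the grid.

\begin{lemma}\label{gap}
If $p$ sets cover $\Omega$, then some independent set $S$ has $\sigma(S)=1$ and $C(S)=1$. If~\eqref{no} holds, then every nonempty independent set $S$ satisfies $C(S)+0.345\,(\sigma(S)-1)\ge1.7557$.
\end{lemma}

\begin{proof}
Given a cover by $p$ sets, open $h_A$ and $x_{AB}$ for all $A,B$ in the cover, and open all spokes that the matroid still permits. The grid clients pay $6/7$, and the clients at the $p^2$ closed spokes pay $1/7$.

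Now assume~\eqref{no}, and let $S$ be independent. Let $n_A$ be the number of sets $B$ with $x_{AB}\in S$, and put
\[
a=\frac1{p^2}\sum_{A:\,h_A\in S}n_A,\qquad b=\frac1{p^2}\sum_{A:\,h_A\notin S}n_A .
\]
Then $\sigma(S)=a+b$, and the clients at the spokes pay at least $(a+2b)/7$. The grid clients pay $\frac67(1+2\beta)$, where $\beta$ is the fraction of them that have no open server at distance $1$.

For fixed $u$, the covered clients $(u,v)$ are those with $v$ in a union of at most $\sum_{A\ni u}n_A$ sets. So~\eqref{no} gives
\[
\beta\ge\frac1{|\Omega|}\sum_{u\in\Omega}\exp\Bigl(-\sum_{A\ni u}n_A/p\Bigr)-\e .
\]
Form a random family $\mathcal R\subseteq\Ac$ by including each $A$ independently with probability $1-e^{-n_A/p}$. The average on the right is the expected fraction of $\Omega$ that $\mathcal R$ leaves uncovered. Applying~\eqref{no} again, and then Jensen's inequality, gives $\beta\ge\exp(-\E|\mathcal R|/p)-2\e$.

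At most $p$ hubs are open, so by concavity their sets contribute at most $p(1-e^{-a})$ to $\E|\mathcal R|$. The other sets contribute at most $pb$. Since $e^{-y}\ge(2-y)/e$ for all $y$, we obtain $\beta\ge(1-b+e^{-a})/e-2\e$. Write $g=12/e$, so that $4.4145<g<4.415$. Then
\begin{align*}
7C(S)+2.415\,(a+b-1)&\ge 3.585+g+(4.415-g)\,b+3.415\,a+ge^{-a}-24\e\\
&\ge3.585+g+3.415\Bigl(1+\ln\frac g{3.415}\Bigr)-24\e\ \ge\ 12.29 .
\end{align*}
The second inequality drops the term in $b$ and minimizes over $a$. The last uses $\ln(g/3.415)>0.2567$. Dividing by $7$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hardthm}]
For (i), allow at most $p^2$ servers. By Lemma~\ref{gap}, the optimum is at most $1$ if $p$ sets cover $\Omega$, and at least $1.7557$ if~\eqref{no} holds.

For (ii), drop this budget and give each server the opening cost $0.345/(1.755\,p^2)$. If $p$ sets cover $\Omega$, then an LMP $1.755$-approximation returns a set $S$ with $0.345\,\sigma(S)+C(S)\le0.345+1.755$. If~\eqref{no} holds, then by Lemma~\ref{gap} no such set exists.
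\end{proof}

The argument needs either the budget or the LMP weighting to keep a solution from opening extra servers. It therefore does not decide whether ordinary matroid median is harder than $k$-median.

\appendix
\section{A logarithmic lower bound when the clients stay in place}\label{inplace}
Consider the points $1,\dots,n$ on a line. Each point $j$ is both a facility and a client of demand $2^{-j}$. For $j\ge2$, the set $S_j=\{1,\dots,j-1\}$ has $C(S_j)\le\sum_{\ell\ge0}(\ell+1)2^{-j-\ell}=4\cdot2^{-j}$.

Let $c'$ be any ultrametric on these points with $c'\ge c$. With the same demands, the connection cost of $S_j$ under $c'$ is at least $2^{-j}c'(j,S_j)$. For $s\ge0$, the relation $c'\le s$ is an equivalence relation whose classes have at most $s+1$ points. The leftmost point $j$ of each class, other than the point $1$, has $c'(j,S_j)>s$. Hence
\[
\sum_{j=2}^nc'(j,S_j)\ge\int_0^{n-1}\Bigl(\frac n{s+1}-1\Bigr)ds\ge(n-1)(\ln n-1).
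\]
So for every distribution over such ultrametrics, the expected connection cost of some $S_j$ is at least $\frac14(\ln n-1)\,C(S_j)$.

\end{document}
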